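\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[all]{xy}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\calO}{\mathcal{O}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\G}{\mathbf{G}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
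\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}

\begin{document}

\title{Contractions of algebraic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Artin's theorem on the existence of contractions for algebraic stacks with affine stabilizers, of finite type over an excellent ring: every formal contraction of a closed substack comes from a unique algebraic one. The stacks may be singular or wild, and the contraction need not be representable. We also show that the theorem fails for every connected complex stabilizer group that is not affine.
\end{abstract}

\maketitle

\section{Introduction}

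\subsection{Background}

Our aim in this paper is to construct birational contractions of algebraic stacks from formal data. To explain the issue, recall that blowing up is a local construction, while blowing down is not. Grauert \cite{Gra62} showed that a negative definite curve on a smooth complex surface can be contracted analytically, but the result need not be a variety. Artin \cite[Theorem 3.1]{Art70} found that this difficulty disappears for algebraic spaces, where a closed subspace can be contracted as soon as its formal neighbourhood can:

\begin{theorem}[Artin]
\label{thm:Artin}
Let $X'$ be an algebraic space of finite type over an excellent ring\footnote{Artin works over a field or an excellent Dedekind domain. For more general bases, see \cite[Tag 0GH7]{Stacks}.}, and let $\wh{X'}$ be its completion along a closed subset $Y'$. Then any formal modification $\ff:\wh{X'} \to \fX$ is the completion of a proper map $f:X' \to X$ of finite type algebraic spaces along a closed subset $Y \subset X$, where $f^{-1}(Y) = Y'$ and $f$ is an isomorphism over $X - Y$.
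\end{theorem}

Roughly, a {\em formal modification} is a proper map of formal spaces that is an isomorphism on generic fibres. Theorem \ref{thm:Artin} underlies the standard contractibility criteria \cite[\S 6]{Art70} and, more recently, the Beauville--Laszlo gluing of algebraic spaces \cite{AY24}.

It is natural to ask whether the theorem holds for algebraic stacks. Most foundational results pass from spaces to stacks by smooth descent, but here that method does not get started. The problem is local on $X$, which has yet to be constructed. It is not local on $X'$, since the subvarieties to be contracted do not lift to an atlas. Nor can one simply work with coarse spaces: Rydh \cite{Ryd09} has shown that a contraction of the coarse space of a Deligne--Mumford stack need not come from a contraction of the stack.

\subsection{Contraction results}

We answer this question under a hypothesis that holds in most moduli problems:

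\begin{theorem}
\label{thm:Main}
Let $X'$ be an algebraic stack of finite type over an excellent ring, let $\wh{X'}$ be its completion along a closed subset $Y'$, and let $\ff:\wh{X'} \to \fX$ be a formal modification. Assume that $X'$ and $\fX$ have affine stabilizers. Then $\ff$ is the completion of a proper map $f:X' \to X$ of finite type algebraic stacks along a closed subset $Y \subset X$, where $f^{-1}(Y) = Y'$ and $f$ is an isomorphism over $X - Y$. Moreover,
\[ \xymatrix{ \wh{X'} \ar[r] \ar[d]_{\ff} & X' \ar[d]^f \\ \fX \ar[r] & X } \]
is a pushout among noetherian algebraic stacks with affine stabilizers, so $f$ is unique.
\end{theorem}

Formal modifications of stacks are defined in Definition \ref{def:FormalModification}. They include every representable map that satisfies Artin's conditions smooth-locally on $\fX$, as well as non-representable maps such as formal weighted blowups and root stacks. There is no assumption on the characteristic or on the singularities. The stabilizers need not be reductive, and the diagonal need not be separated.

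The remaining hypothesis on the stabilizers cannot be removed:

\begin{theorem}
\label{thm:Sharp}
Let $G$ be a connected algebraic group over $\C$ that is not affine. Then there is a smooth stack $X'$ over $\C$ and a representable formal modification $\ff:\wh{X'} \to \fX$ such that all $\C$-points of $X'$ and $\fX$ have stabilizer $G$, and $\ff$ is not the completion of any modification $X' \to X$.
\end{theorem}

For arbitrary stabilizers, Theorem \ref{thm:Criterion} gives a necessary and sufficient condition for the contraction to exist.

\subsection{Applications to birational geometry}

By Theorem \ref{thm:Main}, the ways of contracting $Y' \subset X'$ among stacks with affine stabilizers depend only on $\wh{X'}$. Together with Artin's theorem on dilatations, it also shows that flips and similar surgeries can be carried out formally:

\begin{corollary}
\label{cor:Flips}
Let $X^-$ be an algebraic stack of finite type over an excellent ring, and let $\wh{X^-}$ be its completion along a closed subset. Let
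\[ \wh{X^-} \longleftarrow \fX' \longrightarrow \fX^+ \]
be formal modifications, the first of which is representable and satisfies Artin's conditions (Remark \ref{rem:ArtinConditions}). If $X^-$ and $\fX^+$ have affine stabilizers, then this diagram is the completion of a unique diagram of modifications $X^- \leftarrow X' \to X^+$.
\end{corollary}

In particular, $\fX^+$ is algebraizable. The next example shows that Theorem \ref{thm:Main} goes beyond an equivariant form of Theorem \ref{thm:Artin}, even when the input consists of quotient stacks.

\begin{example}
\label{ex:NonQuotient}
Let $M'$ be the blowup of $\P^2_{\C}$ at ten points of a smooth cubic. The strict transform of the cubic has self-intersection $-1$, so it contracts to a point of an algebraic space $M$. Twisting by a line bundle $L$ on $\wh{M'}$ gives a formal modification
\[ \wh{M'} \times B\G_m \to \wh{M} \times B\G_m, \]
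and hence a contraction $M' \times B\G_m \to X$. For very general $L$, the stabilizers act trivially on every vector bundle on $X$ (see \S \ref{sec:Twists}). Thus $X$ is not the quotient of an algebraic space by a linear algebraic group.
\end{example}

\subsection{The main intermediate result}

Most of the work goes into finding an atlas of $X'$ that is adapted to $\ff$. The pullback to $\wh{X'}$ of an affine chart of $\fX$ is a formal stack, usually not affine, and we must extend it away from $Y'$. For affine stabilizers the result reads as follows; the general statement is Theorem \ref{thm:Charts}.

\begin{theorem}
\label{thm:ChartsIntro}
In the situation of Theorem \ref{thm:Main}, there is a smooth cover $\Spf(B) \to \fX$ such that
\[ \Spf(B) \longleftarrow \Spf(B) \times_{\fX} \wh{X'} \longrightarrow \wh{X'} \]
is the completion of a diagram $V \leftarrow V' \to X'$, where $V$ is an affine scheme of finite type, $V' \to V$ is a modification, and $V' \to X'$ is smooth and representable.
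\end{theorem}

Tannaka duality turns the formal diagram into an algebraic one over $\Spec(B)$. We approximate the latter by a diagram of finite type, in a way that preserves flatness over $X'$. A finite determinacy argument then shows that a close enough approximation has the same completion. Theorem \ref{thm:Main} follows by applying this construction repeatedly to the terms of a \v{C}ech nerve. We use neither Theorem \ref{thm:Artin} nor Artin's representability criteria in this proof, so it also gives a different route to the classical statement.

\subsection{Relation to earlier work}

The closest result that we know is due to Arena, Di Lorenzo, Inchiostro, Mathur, Obinna and Pernice \cite{ADI23}. Over an algebraically closed field, they contract a weighted projective bundle with fibrewise normal bundle $\calO(-1)$ inside a smooth, tame, separated Deligne--Mumford stack. Their method is to apply Artin's results to the coarse space and then rebuild the stack structure. Ghosh and Klingner \cite{GK26} study the complementary problem of recognizing a given contraction of smooth Deligne--Mumford stacks as a blowup. For general formal modifications, Theorem \ref{thm:Main} appears to be new even for Deligne--Mumford stacks.

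We use Tannaka duality in the form proved by Hall and Rydh \cite{HR19}, which extends work of Lurie \cite{Lur04}. The technique of deducing algebraization and pushout statements from it, as in \S \ref{sec:Formal}, comes from those papers and from Bhatt and Halpern-Leistner \cite{BHL17}. Approximating equations together with their relations, as in Lemma \ref{lem:Approx}, is the method of Conrad and de Jong \cite{CdJ02}; it is used in \cite{AHHR24} to algebraize {\em affine} formal charts of a given stack. Lemma \ref{lem:Determinacy} is a variant of the finite determinacy of exceptional embeddings, due to Grauert \cite{Gra62} and Hironaka--Rossi \cite{HiR64}, and its proof is a Newton iteration of the kind used by Elkik \cite{Elk73}.

\subsection{Notation and conventions}

We fix an excellent ring $\Lambda$; all rings, stacks and maps are over $\Lambda$. Algebraic stacks are as in \cite{Stacks}, and those called noetherian or of finite type are understood to be quasi-separated. Diagrams, limits and uniqueness assertions are $2$-categorical. When an ideal has been fixed, a subscript $n$ denotes the closed substack defined by its $n$-th power. Simplicial degrees are written as superscripts.

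Adic completions of excellent rings are excellent \cite{KS21}. We freely use finiteness of coherent cohomology, the theorem on formal functions, and Grothendieck's existence theorem for proper stacks over noetherian rings \cite{Ols05,Ols07}.

\section{Formal modifications}
\label{sec:Formal}

In this section we define the objects in Theorem \ref{thm:Main} and prove the pushout assertion.

\begin{definition}
A {\em pair} is a noetherian algebraic stack $X$ with a closed subset $Y$, which we usually omit from the notation. We write $X^\circ = X - Y$, and $\wh{X} \subset X$ for the completion along $Y$. A {\em map of pairs} $(X',Y') \to (X,Y)$ is a map $f:X' \to X$ with $f^{-1}(Y) = Y'$. It is a {\em modification} if it is proper with finite diagonal\footnote{The diagonal of a proper map is automatically finite when the source has affine stabilizers.} and $f^\circ$ is an isomorphism.
\end{definition}

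\begin{definition}
A {\em formal stack} is the colimit $\fX$ of a sequence of closed immersions $X_1 \to X_2 \to \cdots$ of algebraic stacks of finite type such that, for $m \leq n$, the ideal of $X_m$ in $X_n$ is the $m$-th power of the ideal of $X_1$. A map $\fX' \to \fX$ of formal stacks is {\em adic} if each $X'_n := \fX' \times_{\fX} X_n$ is an algebraic stack of finite type. Properties of $\fX$ (such as being affine, or a formal algebraic space) and of adic maps (such as being smooth, or representable) are defined by imposing them for all $n$.
\end{definition}

The affine formal stacks are the $\Spf(B)$, where $B$ is noetherian and complete along an ideal $I$ with $B/I$ of finite type. Such a $B$ is a quotient of some $\Lambda[y_1,\dots,y_s][[x_1,\dots,x_r]]$, and hence is excellent. We regard $\Spec(B)$ as a pair using $V(I)$.

A {\em chart} of $\fX$ is a smooth map $\Spf(B) \to \fX$. Surjective charts exist. Indeed, a smooth cover of $X_n$ by an affine scheme lifts to $X_{n+1}$, because the obstruction lies in an $\mathrm{Ext}^2$ group of a vector bundle on an affine scheme \cite[Theorem 1.4]{Ols06}.

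\begin{definition}
\label{def:FormalModification}
Let $\ff:\fX' \to \fX$ be an adic map. A chart $\Spf(B) \to \fX$ is {\em admissible} if the base change of $\ff$ to $\Spf(B)$ is the completion of a modification $W' \to W := \Spec(B)$. We call $\ff$ a {\em formal modification} if it has a surjective admissible chart.
\end{definition}

\begin{remark}
\label{rem:ArtinConditions}
For formal algebraic spaces, Artin's definition \cite[Definition 1.7]{Art70} is intrinsic. In the language of \cite{Stacks}, it asks that $\ff$ be proper, rig-\'etale and rig-surjective, with rig-surjective diagonal. His theorem on dilatations says that, for a pair $V$ which is an algebraic space, completion is an equivalence from representable modifications of $V$ to maps with target $\wh{V}$ satisfying these conditions. See \cite[Theorem 3.2]{Art70} when $V$ has finite type, and \cite[Tag 0ARB and the following sections]{Stacks} for any noetherian $V$.

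We say that a representable adic map of formal stacks {\em satisfies Artin's conditions} if its base change to every chart does. Taking $V = \Spec(B)$ above shows that every chart is then admissible. For non-representable maps we do not attempt an intrinsic description, and local algebraizability over $\Spec(B)$ is the definition.
\end{remark}

\begin{definition}
A {\em contraction datum} $(X',\ff)$ is a pair $X'$ of finite type together with a formal modification $\ff:\wh{X'} \to \fX$. A map of contraction data consists of a map of the pairs, a map of the formal targets, and a $2$-isomorphism making the resulting square commute. Every modification $f:X' \to X$ of pairs of finite type gives a datum $(X',\wh{f})$. A {\em contraction} of $(X',\ff)$ is such an $f$ together with an isomorphism $\wh{X} \simeq \fX$ under $\wh{X'}$.
\end{definition}

Contractions have the following universal property:

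\begin{proposition}
\label{prop:Pushout}
Let $f:X' \to X$ be a modification of pairs of finite type, and let $Q$ be a noetherian algebraic stack with affine stabilizers. Then
\[ \Map(X,Q) \simeq \Map(X',Q) \times_{\Map(\wh{X'},Q)} \Map(\wh{X},Q). \]
\end{proposition}

The proof rests on \cite[Theorem 1.1]{HR19}:

\begin{theorem}[Hall--Rydh]
\label{thm:HR}
Let $Q$ be a noetherian algebraic stack with affine stabilizers, and let $T$ be a locally excellent algebraic stack. Then pullback identifies the groupoid of all maps $T \to Q$ with the groupoid of right exact symmetric monoidal functors $\Coh(Q) \to \Coh(T)$.
\end{theorem}

This concerns maps over $\Spec(\mathbf{Z})$. Its consequences below hold equally for maps over a noetherian base ring, as one sees by applying them to both $Q$ and the spectrum of that ring. The first consequence is noted in the introduction of \cite{HR19}:

\begin{lemma}
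\label{lem:Effective}
Let $\Spf(B)$ be an affine formal stack, let $T$ be a proper $B$-stack, and let $Q$ be as above. Then $\Map(T,Q) \simeq \Map(\wh{T},Q)$.
\end{lemma}

\begin{proof}
The existence theorem gives $\Coh(T) \simeq \lim \Coh(T_n)$, and tensor products and cokernels in the limit are computed termwise. Now apply Theorem \ref{thm:HR} to $T$ and to each $T_n$.
\end{proof}

In particular, a proper $B$-stack with finite diagonal is determined by its completion. Hence the modification $W'$ attached to an admissible chart is unique.

\begin{proof}[Proof of Proposition \ref{prop:Pushout}]
All four terms satisfy smooth descent on $X$, so we may assume $X = \Spec(A)$. Let $W = \Spec(\wh{A})$ and $W' = X' \times_X W$. The maps $W \to X$ and $W' \to X'$ are flat and affine, and they are isomorphisms over all thickenings of the closed subsets. Note also that $X'^\circ = X^\circ$ and $W'^\circ = W^\circ$. Formal gluing of modules (\cite[Proposition 4.2]{FR70}, \cite{MB96}), applied smooth-locally, therefore gives
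\[ \Coh(X) \simeq \Coh(X^\circ) \times_{\Coh(W^\circ)} \Coh(W), \qquad \Coh(X') \simeq \Coh(X^\circ) \times_{\Coh(W^\circ)} \Coh(W'). \]
All these stacks have finite type over an excellent ring. By Theorem \ref{thm:HR}, both formulas remain true with $\Map(-,Q)$ in place of $\Coh(-)$. Combining them yields
\[ \Map(X,Q) \simeq \Map(X',Q) \times_{\Map(W',Q)} \Map(W,Q), \]
and Lemma \ref{lem:Effective} lets us replace $W'$ and $W$ by $\wh{X'}$ and $\wh{X}$.
\end{proof}

\begin{corollary}
\label{cor:FullyFaithful}
The functor $f \mapsto (X',\wh{f})$ is fully faithful on modifications of pairs of finite type with affine stabilizers.
\end{corollary}

\begin{proof}
Let $X' \to X$ and $Q' \to Q$ be two such modifications. By Proposition \ref{prop:Pushout}, a map between their contraction data extends uniquely to a map $X \to Q$. This carries $\wh{X}$ into $\wh{Q}$, and $X^\circ = X'^\circ$ into $Q'^\circ = Q^\circ$, so it is a map of pairs.
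\end{proof}

We will also need to test properties of a map separately on the open part and on the completion:

\begin{lemma}
\label{lem:Pieces}
Let $g$ be a map of pairs of finite type. If $\wh{g}$ is smooth, then $g$ is smooth on a neighbourhood of the closed subset. If $\wh{g}$ and $g^\circ$ are both representable (resp.\ isomorphisms), then so is $g$.
\end{lemma}

\begin{proof}
The first claim follows from the local criterion for flatness and the openness of the smooth locus. Representability can be tested on the stabilizers of geometric points. If $\wh{g}$ and $g^\circ$ are isomorphisms, then $g$ is smooth and representable, and each of its geometric fibres is a point. Such a map is an isomorphism.
\end{proof}

\section{Algebraization of smooth charts}
\label{sec:Charts}

Fix a contraction datum $(X',\ff)$; in this section its stabilizers are arbitrary. An admissible chart gives a modification $W' \to W$ and a smooth representable map $\wh{W'} \to \wh{X'}$. We call the chart {\em effective} if the latter extends to a map $g:W' \to X'$. By Lemma \ref{lem:Effective}, this is automatic when $X'$ has affine stabilizers. Thus Theorem \ref{thm:ChartsIntro} is a special case of the next result, whose proof occupies this section.

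\begin{theorem}
\label{thm:Charts}
Let $\Spf(B) \to \fX$ be an effective admissible chart. Then the diagram $\Spf(B) \leftarrow \wh{W'} \to \wh{X'}$ is the completion of a diagram of pairs $V \leftarrow V' \to X'$, where $V$ is an affine scheme of finite type, $V' \to V$ is a modification, and $V' \to X'$ is smooth and representable.
\end{theorem}

We first fix ideals. A presentation $\fX = \colim X_n$ determines an ideal of definition $I \subset B$, and closed substacks $X'_n \subset X'$ whose union is $\wh{X'}$. If $\calJ$ is the ideal of $X'_1$ in $X'$, then $X'_n$ is defined by $\calJ^n$. The ideals $\calJ\calO_{W'}$ and $I\calO_{W'}$ have the same image in every $\calO_{W'_n}$, so the existence theorem gives
\[ \calJ\calO_{W'} = I\calO_{W'}. \]

The first step is to replace $W'$ by a stack of finite type without losing smoothness over $\wh{X'}$:

\begin{lemma}
\label{lem:Approx}
For every $N \geq 1$, there exist a ring $R$ of finite type, an ideal $\fr \subset R$, a proper $R$-stack $T$ with finite diagonal, and a map $h:T \to X'$ such that:
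\begin{enumerate}
\item $\calJ\calO_T = \fr\calO_T$.
\item $T_N \simeq W'_N$ over $X'$.
\item $T_n \to X'_n$ is smooth and representable for all $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a polynomial ring $P = \Lambda[x_1,\dots,x_r,y_1,\dots,y_s]$, with $(x)$-adic completion $\wh{P}$, and a surjection $\wh{P} \to B$ with $(x)B = I$. Then $W'$ is proper over $\wh{P}$.

We begin by expressing the flatness of $\wh{W'} \to \wh{X'}$ through a finite complex. Choose smooth covers
\[ \Spec(D) \to X' \quad \text{and} \quad \Spec(C) \to W' \times_{X'} \Spec(D), \]
and let $\fj = \calJ D$. The ring $C$ has finite type over $\wh{P}$, and $\fj C = (x)C$. We use the local criterion for flatness in the following form, valid for any noetherian $D$-algebra $C'$ (apply \cite[Theorem 22.3]{Mat86} to the localization of $C'$ at $1 + \fj C'$):
\begin{itemize}
\item[$(*)$] $C'/\fj^nC'$ is flat over $D/\fj^n$ for all $n$ if and only if this holds for $n = 1$ and $\Tor_1^D(C',D/\fj) = 0$.
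\end{itemize}
In particular, $\Tor_1^D(C,D/\fj) = 0$.

Choose a $D$-algebra map $D[z] \to C$, with finitely many variables $z$, whose image contains generators of $C$ over $\wh{P}$, the images of the $y_j$, and coefficients expressing the images of the $x_i$ as elements of $\fj C$. Then $P \to C$ lifts to a map $P \to D[z]$ that carries each $x_i$ into $\fj D[z]$. For a $P$-algebra $S$, put
\[ F_S := S \otimes_P D[z]. \]
This ring is finitely presented over $S$, and it is flat over $D$ when $S$ is flat over $P$. By the choice of the lift, $F_S/\fj F_S$ depends only on $S/(x)$. The map $F_{\wh{P}} \to C$ is surjective, so we can find a complex
\[ K = \big( F_{\wh{P}}^{\oplus b} \to F_{\wh{P}}^{\oplus a} \to F_{\wh{P}} \big) \]
in homological degrees $2,1,0$ with $H_0(K) = C$ and $H_1(K) = 0$. Its terms are flat over $D$, whence
\[ H_1(K/\fj K) = \Tor_1^D(C,D/\fj) = 0. \]

Write $\wh{P}$ as the union of its finitely generated $P$-subalgebras. By the standard limit arguments \cite[Appendix B]{Ryd15}, there is one such subalgebra $S$, together with the following data, which recover $W'$, $g$, $K$ and the cover by $\Spec(C)$ after base change to $\wh{P}$:
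\begin{enumerate}
\item[(a)] A proper $S$-stack $T_S$ with finite diagonal, and a map $T_S \to X'$ with $\calJ\calO_{T_S} = (x)\calO_{T_S}$.
\item[(b)] A complex $K_S = (F_S^{\oplus b} \to F_S^{\oplus a} \to F_S)$, not necessarily exact.
\item[(c)] A smooth cover $\Spec(H_0(K_S)) \to T_S \times_{X'} \Spec(D)$ over $S \otimes_\Lambda D$.
\end{enumerate}
Let $P^h$ be the henselization of $P$ along $(x)$. Since $P$ is excellent, approximation for henselian pairs \cite[Tag 0AH5]{Stacks} gives a $P$-algebra map $S \to P^h$ that is congruent to $S \to \wh{P}$ modulo $(x)^N$. It factors through an \'etale $P$-algebra $R$ with $R/(x) = P/(x)$. Put $\fr = (x)R$, and define $T$, $h$ and a complex $K'$ by base change along $S \to R$. Then (1) holds. So does (2), since both sides are obtained from $T_S$ by base change along the same map $S \to P/(x)^N$.

It remains to prove (3). Let $C' = H_0(K')$. The terms of $K'$ are flat over $D$, and $K'/\fj K' \simeq K/\fj K$. Adding free summands to $K'$ in degree $2$ makes it the beginning of a flat resolution of $C'$. Hence $\Tor_1^D(C',D/\fj)$ is a quotient of $H_1(K'/\fj K') = 0$. Also, $C'/\fj C' \simeq C/\fj C$ is flat over $D/\fj$. By $(*)$ and (c), each $T_n \to X'_n$ is flat. Its reduction modulo the nilpotent ideal $\calJ$ is $W'_1 \to X'_1$, so it is smooth and representable.
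\end{proof}

To compare $\wh{T}$ with $\wh{W'}$, we need a uniform bound on cohomology. This is where we use that $W' \to W$ is an isomorphism away from $V(I)$.

\begin{lemma}
\label{lem:Uniform}
Let $\Theta$ be a coherent sheaf on $W'$. There is an integer $e \geq 0$ such that
\[ H^1(W', I^{a+e}\Theta/I^{b+e}\Theta) \to H^1(W', I^a\Theta/I^b\Theta) \]
is zero for all $b \geq a \geq 0$.
\end{lemma}

\begin{proof}
Fix $i \in \{1,2\}$, and put $M_n = H^i(W',I^n\Theta)$. Finiteness of cohomology, applied over the Rees algebra $\bigoplus I^nt^n$, shows that $\bigoplus M_n$ is a finitely generated module over that algebra. Say it is generated in degrees $\leq d$. Each $M_n$ is a finite $B$-module supported on $V(I)$. Hence some $I^k$ kills $M_0,\dots,M_d$, and therefore kills every $M_n$. For $n \geq d$, we have $M_{n+k} = I^kt^k \cdot M_n$. For $u \in I^k$, the composite of $ut^k:M_n \to M_{n+k}$ with the natural map $M_{n+k} \to M_n$ is multiplication by $u$, which is zero. So the natural map is zero. We conclude that there is an integer $c$ for which
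\[ H^i(W',I^{n+c}\Theta) \to H^i(W',I^n\Theta) \]
vanishes for all $n \geq 0$ and $i \in \{1,2\}$.

Take $e = 2c$. Given a class in $H^1(I^{a+2c}\Theta/I^{b+2c}\Theta)$, let $\alpha$ be its image in $H^1(I^{a+c}\Theta/I^{b+c}\Theta)$. The boundary of $\alpha$ in $H^2(I^{b+c}\Theta)$ comes from $H^2(I^{b+2c}\Theta)$, so it vanishes. Thus $\alpha$ lifts to $H^1(I^{a+c}\Theta)$, and this group maps to zero in $H^1(I^a\Theta)$.
\end{proof}

It follows that $\wh{W'}$ is finitely determined as a smooth formal stack over $\wh{X'}$:

\begin{lemma}
\label{lem:Determinacy}
There is an integer $N$ with the following property. If $\fT = \colim T_n \to \wh{X'}$ is smooth and representable, and $T_N \simeq W'_N$ over $X'_N$, then $\fT \simeq \wh{W'}$ over $\wh{X'}$.
\end{lemma}

\begin{proof}
By the existence theorem, there is a coherent sheaf $\Theta$ on $W'$ whose restriction to each $W'_n$ is the tangent bundle of $W'_n \to X'_n$. Let $e$ be given by Lemma \ref{lem:Uniform}, and put $N = 2e+1$. All maps in this proof are over $\wh{X'}$; they form sets, by representability.

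Suppose given an isomorphism $\varphi:W'_n \to T_n$ with $n \geq N$. Its differential identifies $\varphi^*\Omega^1_{T_n/X'_n}$ with the dual of $\Theta|_{W'_n}$. For $a \leq n$ and $a \leq b \leq 2a$, let $E(a,b)$ be the sheaf on the lisse-\'etale site of $W'$ of extensions of $\varphi|_{W'_a}$ to a map $W'_b \to \fT$. The thickening $W'_a \subset W'_b$ has square zero, and $\fT \to \wh{X'}$ is smooth. Hence $E(a,b)$ is a torsor under
\[ \Theta \otimes (I^a\calO_{W'}/I^b\calO_{W'}) = I^a\Theta/I^b\Theta. \]
Restriction gives a map of torsors $E(n,2n-e) \to E(n-e,2n-2e)$, compatible with the natural map on coefficients. Lemma \ref{lem:Uniform} shows that the second torsor is trivial. We obtain a map
\[ \varphi':W'_{2n-2e} \to T_{2n-2e} \]
that agrees with $\varphi$ on $W'_{n-e}$. Its source and target are flat over $X'_{2n-2e}$, and it is an isomorphism modulo $\calJ$, so it is an isomorphism.

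Since $2n - 2e > n$, we can iterate. This gives isomorphisms $\varphi_k:W'_{n_k} \to T_{n_k}$ with $n_k \to \infty$, such that $\varphi_{k+1}$ and $\varphi_k$ agree on $W'_{n_k - e}$. Their limit is the required isomorphism.
\end{proof}

The last ingredient recovers $B$ from the ring of functions on $W'$:

\begin{lemma}
\label{lem:Pinch}
Let $B \to \wt{B}$ be a finite ring map whose kernel and cokernel are killed by a power of $I$. Assume that $\wt{B}$, with its $I$-adic topology, is the completion of a finite type ring $\wt{A}$ along some ideal. Then $A := \wt{A} \times_{\wt{B}} B$ has finite type, $\wt{A}$ is finite over $A$, and $B$, with its $I$-adic topology, is the completion of $A$ along an ideal $\fa$.
\end{lemma}

\begin{proof}
By Artin--Rees, some $I^m$ with $m \geq 1$ maps injectively to $\wt{B}$. If $I^k$ kills the cokernel, then $\wt{J} := I^{m+k}\wt{B}$ lies in the image of $I^m$. Let $J \subset I^m$ be its preimage. This is an ideal of $B$ that contains $I^{m+k}$ and maps isomorphically onto $\wt{J}$. Hence
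\[ B = \wt{B} \times_{\wt{B}/\wt{J}} B/J \quad \text{and} \quad A = \wt{A} \times_{\wt{B}/\wt{J}} B/J. \]
The map $\wt{A} \to \wt{B}/\wt{J}$ is surjective, so $A \to B/J$ is surjective as well. Let $\fa$ be the common kernel of these two maps; then $\wt{B}$ is the $\fa$-adic completion of $\wt{A}$. Since $\wt{A}/\fa$ is finite over $A/\fa$, the ring $\wt{A}$ is finite over $A$. Thus the finite type ring $\wt{A} \times B/J$ is finite over its subring $A$, and $A$ has finite type by the Artin--Tate lemma. Completing the exact sequence of finite $A$-modules
\[ 0 \to A \to \wt{A} \oplus B/J \to \wt{B}/\wt{J} \to 0 \]
along $\fa$ shows that $\wh{A} = B$ and $\fa B = J$.
\end{proof}

We can now assemble the chart:

\begin{proof}[Proof of Theorem \ref{thm:Charts}]
Choose $N$ as in Lemma \ref{lem:Determinacy}, and then choose $(R,\fr,T,h)$ as in Lemma \ref{lem:Approx}. We obtain an isomorphism $\wh{T} \simeq \wh{W'}$ over $\wh{X'}$.

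Put $\wt{A} = \Gamma(T,\calO_T)$ and $\wt{B} = \Gamma(W',\calO_{W'})$. These rings are finite over $R$ and $B$ respectively. The map $B \to \wt{B}$ is an isomorphism away from $V(I)$, so its kernel and cokernel are killed by a power of $I$. By the theorem on formal functions, the $\fr$-adic completion of $\wt{A}$ is
\[ \lim \Gamma(T_n,\calO) \simeq \lim \Gamma(W'_n,\calO) = \wt{B}. \]
The maps $T \to \Spec(\wt{A})$ and $W' \to \Spec(\wt{B})$ are proper with dense image, hence surjective. Therefore $\fr\wt{B}$ and $I\wt{B}$ have the same radical, namely the ideal of functions vanishing at every point of $T_1 \simeq W'_1$. So Lemma \ref{lem:Pinch} applies. Let $V$ be the resulting pair $(\Spec(A),V(\fa))$. The composite $T \to \Spec(\wt{A}) \to V$ is a proper map of pairs with finite diagonal. Its completion is $\wh{W'} \to \Spf(B)$, since the two induce the same map on rings of functions.

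The proper $B$-stacks $T \times_V W$ and $W'$ have finite diagonals and isomorphic completions, so they are isomorphic by Lemma \ref{lem:Effective}. Thus $T^\circ \to V^\circ$ becomes an isomorphism after the base change $A \to B$. As $B$ is faithfully flat over $(1+\fa)^{-1}A$, it becomes an isomorphism after inverting a single element of $1 + \fa$. After this localization, which does not affect completions, $T \to V$ is a modification.

By Lemma \ref{lem:Pieces}, the closed locus where $h$ is not smooth lies in $T^\circ$. Its image in $V$ is closed and misses $V(\fa)$, so inverting another element of $1 + \fa$ makes $h$ smooth. Since $T^\circ$ is now a scheme, the same lemma shows that $h$ is representable. We take $V' = T$.
\end{proof}

\section{Existence of contractions}
\label{sec:Existence}

This section proves the following criterion, which has no hypothesis on stabilizers:

\begin{theorem}
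\label{thm:Criterion}
A contraction datum has a contraction if and only if it has a surjective effective admissible chart.
\end{theorem}

We will build $X$ from a groupoid. Theorem \ref{thm:Charts} provides the space of objects, and the space of arrows comes from contracting a simpler datum.

\begin{construction}
\label{cons:Nerve}
Let $(X',\ff)$ be a contraction datum with a surjective effective admissible chart $\fV = \Spf(B) \to \fX$. Choose $V \leftarrow V' \to X'$ as in Theorem \ref{thm:Charts}. Take a smooth cover of $X'^\circ$ by an affine scheme, regarded as a pair with empty closed subset, and add it to both $V$ and $V'$ as a disjoint summand. This makes $V' \to X'$ surjective and does not change completions.

Let $V'^\bullet$ and $\fV^\bullet$ be the \v{C}ech nerves of $V' \to X'$ and $\fV \to \fX$. The completion of $V'^k$ is $\fV^k \times_{\fX} \wh{X'}$. Writing $\ff^k$ for its projection to $\fV^k$, we obtain a simplicial contraction datum $(V'^\bullet,\ff^\bullet)$. Its terms have the following properties:
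\begin{enumerate}
\item $V'^k$ has finite stabilizers, since it is representable over $V'$.
\item $\fV^k$ is a formal algebraic space.
\item Every chart $\Spf(B') \to \fV^k$ is admissible for $\ff^k$. Indeed, a projection $\fV^k \to \fV$ gives a map $B \to B'$, and one can use the modification $W' \otimes_B B'$.
\end{enumerate}
\end{construction}

The reduction to the terms of the nerve is as follows:

\begin{lemma}
\label{lem:Descent}
In Construction \ref{cons:Nerve}, if each $(V'^k,\ff^k)$ has a contraction, then so does $(X',\ff)$.
\end{lemma}

\begin{proof}
Let $V'^k \to V^k$ be a contraction, with $V^0 = V$. The open part of $V^k$ is the $k$-th term of the \v{C}ech nerve of $V^\circ \to X'^\circ$, and its completion is $\fV^k$. Both have trivial stabilizers, so $V^k$ is an algebraic space. By Corollary \ref{cor:FullyFaithful}, the simplicial structure on $(V'^\bullet,\ff^\bullet)$ lifts uniquely to a map $V'^\bullet \to V^\bullet$ of simplicial pairs.

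Passing to open parts and to completions commutes with fibre products of pairs. Hence Lemma \ref{lem:Pieces} lets us check the following assertions after each of these two operations:
\begin{enumerate}
\item $V^\bullet$ is a groupoid object.
\item The face maps $V^1 \to V^0$ are smooth.
\item For every simplicial operator, the map $V'^k \to V^k \times_{V^l} V'^l$ is an isomorphism.
\end{enumerate}
After either operation, $V^\bullet$ is the \v{C}ech nerve of a smooth cover, and $V'^\bullet \to V^\bullet$ is pulled back from the base of that cover. So all three assertions hold.

Let $X$ be the quotient of the smooth groupoid $V^1 \rightrightarrows V^0$. It is an algebraic stack of finite type. The closed subset of $V^0$ is invariant because the face maps are maps of pairs, so $X$ is a pair. By smooth descent, $X^\circ \simeq X'^\circ$ and $\wh{X} \simeq \fX$. The map $V'^\bullet \to V^\bullet$ induces a map $f:X' \to X$ with completion $\ff$, and (3) gives $X' \times_X V \simeq V'$. Since $V' \to V$ is a modification, so is $f$.
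\end{proof}

To begin the induction, we need to know that the problem only depends on an open neighbourhood of the closed subset:

\begin{lemma}
\label{lem:Local}
Let $(X',\ff)$ be a contraction datum, and let $U' \subset X'$ be an open substack containing the closed subset. If $(U',\ff)$ has a contraction, then so does $(X',\ff)$.
\end{lemma}

\begin{proof}
Let $U' \to U$ be a contraction, and let $X$ be obtained by gluing $U$ and $X'^\circ$ along their common open substack $U^\circ \simeq U'^\circ$. The evident map $X' \to X$ restricts to $U' \to U$ over $U$, and to an isomorphism over $X'^\circ$. So it is a contraction.
\end{proof}

The next lemma treats the data that occur in Construction \ref{cons:Nerve}:

\begin{lemma}
\label{lem:Spaces}
Let $(X',\ff)$ be a contraction datum such that $X'$ has affine stabilizers, $\fX$ is a formal algebraic space, and every chart is admissible. Then $(X',\ff)$ has a contraction.
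\end{lemma}

\begin{proof}
Every chart is effective by Lemma \ref{lem:Effective}. Thus Construction \ref{cons:Nerve} applies to any surjective chart, and the data $(V'^k,\ff^k)$ again satisfy the hypotheses of the lemma. By Lemma \ref{lem:Descent}, it is enough to contract these. We proceed in three steps.

\medskip
\noindent {\em The affine case.} If $\fX$ is affine, use the identity as a chart. Then $V' \to X'$ is an isomorphism on completions, so it is \'etale on an open neighbourhood $U'$ of the closed subset. The complement of $U'$ is closed in $V'$ and lies in $V'^\circ \simeq V^\circ$. As $V' \to V$ is proper, $U'$ is the preimage of an open subscheme $U \subset V$ containing the closed subset. Since $U' \to X'$ is \'etale and representable, the diagonal $U' \to V'^k$ is an open immersion. It is also an isomorphism on completions, and $\fV^k = \fX = \wh{U}$. So $U' \to U$ is a contraction of $(U',\ff^k)$, and Lemma \ref{lem:Local} applies.

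\medskip
\noindent {\em The separated case.} If $\fX$ is separated, use any surjective chart. Each $\fV^k$ is affine, so the previous step applies.

\medskip
\noindent {\em The general case.} Again use any surjective chart. Each $\fV^k$ admits a monomorphism to a product of copies of $\fV$, and hence is separated. The previous step applies.
\end{proof}

The main results now follow quickly.

\begin{proof}[Proof of Theorem \ref{thm:Criterion}]
If there is a surjective effective admissible chart, then Lemma \ref{lem:Spaces} contracts each term in Construction \ref{cons:Nerve}, and Lemma \ref{lem:Descent} gives a contraction of $(X',\ff)$. Conversely, let $X' \to X$ be a contraction, and choose a smooth cover $\Spec(A) \to X$. Then $\Spf(\wh{A}) \to \fX$ is a surjective chart. The modification $X' \times_X \Spec(\wh{A}) \to \Spec(\wh{A})$ shows that it is admissible, and the projection to $X'$ shows that it is effective.
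\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
By definition, $\ff$ has a surjective admissible chart, and this chart is effective by Lemma \ref{lem:Effective}. Theorem \ref{thm:Criterion} gives a contraction $X' \to X$. Every point of $X$ lies in $X'^\circ$ or in $\fX$, so $X$ has affine stabilizers. The pushout property is Proposition \ref{prop:Pushout}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Flips}]
Let $V \to X^-$ be a smooth map from an affine scheme. By the theorem on dilatations (Remark \ref{rem:ArtinConditions}), the pullback of $\fX'$ to $\wh{V}$ is the completion of a unique representable modification of $V$. By uniqueness, these modifications are compatible with base change in $V$. They descend to a unique representable modification $X' \to X^-$ with completion $\fX'$, and any modification with this completion is representable by Lemma \ref{lem:Pieces}. The stack $X'$ has affine stabilizers, so Theorem \ref{thm:Main} applies to $\fX' \to \fX^+$.
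\end{proof}

\section{Twisted classifying stacks}
\label{sec:Twists}

In this section we take $\Lambda = \C$, prove Theorem \ref{thm:Sharp}, and justify Example \ref{ex:NonQuotient}. Both come from one construction.

\begin{construction}
\label{cons:Twist}
Let $\pi:M' \to M$ be a modification of algebraic spaces of finite type. Let $G$ be an algebraic group with centre $Z$, and let $L$ be a $Z$-torsor on $\wh{M'}$. Put $X' = M' \times BG$ and $\fX = \wh{M} \times BG$, and define
\[ \ff_L:\wh{X'} \to \fX, \qquad (m,E) \mapsto (\pi(m), E \times^Z m^*L). \]
This is an automorphism of $\wh{X'}$ followed by the completion of $\pi \times \mathrm{id}$. It is therefore a representable formal modification.
\end{construction}

When $G$ is not affine, the obstruction to algebraizing $\ff_L$ comes from a classical fact:

\begin{lemma}
\label{lem:Torsion}
Let $A$ be a complex abelian variety, and let $U$ be a smooth algebraic space of finite type over $\C$. Then every class in $H^1(U,A)$ has finite order.
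\end{lemma}

\begin{proof}
Galois cohomology is torsion, so some positive multiple of a given torsor has a section over a dense open subspace. \'Etale-locally, this section is a rational map from a smooth variety to $A$, and it extends uniquely by Weil's theorem. The local extensions glue by uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Sharp}]
By Chevalley's theorem, $G$ surjects onto a non-zero abelian variety $A$. By Rosenlicht's decomposition \cite{Ros56}, the map $Z \to A$ is also surjective. Choose $\xi \in \Lie(Z)$ with non-zero image $\bar{\xi} \in \Lie(A)$.

Let $\Gamma \subset \P^2$ be a smooth quartic. Let $M$ be the affine cone over $\Gamma$, with the vertex as its closed subset, and let $\pi:M' \to M$ be the blowup of the vertex. Thus $M'$ is the total space of $\calO_\Gamma(-1)$. Choose a \v{C}ech cocycle $(c_{ij})$ representing a non-zero class
\[ c \in H^1(\Gamma,\calO_\Gamma(1)) = H^1(\Gamma,\omega_\Gamma) \simeq \C. \]
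We view the $c_{ij}$ as local functions on $M'$ that are linear on the fibres. They are nilpotent on every thickening $M'_n$ of the zero section, so the cocycle $\exp(c_{ij}\xi)$ defines a $Z$-torsor $L$ on $\wh{M'}$. Let $L_A$ be the induced $A$-torsor. The retraction $M'_2 \to \Gamma$ gives a decomposition
\[ H^1(M'_2,A) \simeq H^1(\Gamma,A) \oplus \big( H^1(\Gamma,\calO_\Gamma(1)) \otimes \Lie(A) \big), \]
under which $L_A$ restricts to $(0,c \otimes \bar{\xi})$. Hence $L_A$ has infinite order.

Suppose that $\ff_L$ is the completion of a modification $f:X' \to X$. Then $f$ is representable, as one sees on stabilizers. Choose a smooth cover $V \to X$ by an affine scheme, so that $V' := V \times_X X'$ is a smooth algebraic space of finite type over $\C$. The trivial $G$-torsor defines a map $s:\wh{M} \to \fX$. Since $\wh{M}$ is the formal spectrum of a complete local ring with residue field $\C$, the map $s$ lifts to $V$. Now consider
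\[ s':\wh{M'} \to X', \qquad m \mapsto (m, G \times^Z m^*L^{-1}). \]
We have $f \circ s' \simeq s \circ \wh{\pi}$, so $s'$ lifts to $V'$. It follows that $L_A^{-1}$ is the pullback of the $A$-torsor on $V'$ classified by $V' \to X' \to BG \to BA$. By Lemma \ref{lem:Torsion}, it has finite order. This is a contradiction.
\end{proof}

\begin{proof}[Proof of the claim in Example \ref{ex:NonQuotient}]
Let $\Gamma \subset M'$ be the contracted cubic. The map $\Pic(\wh{M'}) \to \Pic(\Gamma)$ is surjective, because coherent sheaves on a curve have no $H^2$. The group $\Pic(M')$ and the torsion subgroup of $\Pic(\Gamma)$ are countable. So if $L|_\Gamma$ avoids a certain countable subset of $\Pic(\Gamma)$, then no non-zero power of $L$ extends to $M'$. Fix such an $L$, and let $f:M' \times B\G_m \to X$ be the contraction of $\ff_L$ given by Theorem \ref{thm:Main}.

Let $E$ be a vector bundle on $X$. Let $E_w$ be the weight $w$ summand of $f^*E$, regarded as a vector bundle on $M'$, and let $r$ be its rank. Each weight summand of $E|_{\wh{M} \times B\G_m}$ is free, since $\wh{M}$ is local. Pulling back along $\ff_L$ gives $E_w|_{\wh{M'}} \simeq (L^{\otimes w})^{\oplus r}$. Taking determinants shows that $L^{\otimes wr}$ extends to $M'$, so $wr = 0$. Hence only the weight $0$ occurs. On the other hand, the quotient of an algebraic space by a linear algebraic group always carries a vector bundle on which the stabilizers act faithfully. So $X$ is not such a quotient.
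\end{proof}

\end{document}
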